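# Zeros of the connectedness probability and Sokal's positivity conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the tree inversion enumerator has no zeros in the closed unit disc. Equivalently, the Brown–Colbourn conjecture on reliability roots holds for every complete graph. We deduce that the leading zero $x_0(q)$ of the generating function of graphs, $\sum_n x^nq^{\binom n2}/n!$, is analytic and strictly dominant for all $|q|<1$. We also prove Sokal's conjecture that all Taylor coefficients of $-x_0(q)$ are positive, in the stronger form that $\log(-x_0(q))$ has positive coefficients.

## 1. Introduction

Let
$$F(x,q)=\sum_{n\ge0}q^{\binom n2}\frac{x^n}{n!},\qquad \log F(x,q)=\sum_{n\ge1}C_n(q)\frac{x^n}{n!}.$$
The probability that $G(n,p)$ is connected is $(1-p)^{\binom n2}C_n\big(\frac1{1-p}\big)$. Moreover $C_n(q)=(q-1)^{n-1}I_n(q)$, where $I_n$ counts labelled trees on $n$ vertices by inversions [MR]. In particular $I_n(0)=(n-1)!$ and $I_n(1)=n^{n-2}$.

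Monteil and Nurligareev found the full asymptotic expansion of $C_n(q)$ for $q=2$ [MN1], and later for $q>1$ [MN2]. Their method relies on the divergence of $F$. For $|q|\le1$ the function $F$ is entire in $x$, and its zeros govern $C_n$. This regime is the subject of two long-standing problems.

**Zeros of $C_n$.** Brown and Colbourn [BC] conjectured that the reliability polynomial of a connected graph has all its zeros in $|1-p|\le1$. This holds for series-parallel graphs [W]. It fails in general, and its multivariate form fails already for $K_4$ [RS]. For complete graphs it says that $C_n(q)\ne0$ for $|q|<1$. This case was conjectured by Sokal [S1], and Buys [B] posed it again as an open question in 2026.

**The leading zero.** For small $q$, the function $F(\cdot,q)$ has a zero $x_0(q)$ with
$$-x_0(q)=1+\tfrac12q+\tfrac12q^2+\tfrac{11}{24}q^3+\cdots.$$
Sokal [S1, S2] conjectured that this series converges for $|q|<1$, gives the unique zero of least modulus, and has positive coefficients. He proved analyticity for $|q|<0.44175$ and checked positivity to order 65535; see Kuznetsov [Ku], who extended the numerical evidence to the other zeros. Separation of the zeros in modulus is known for real and purely imaginary $q$ [D]. Positivity is known for the partial theta function, where the factor $1/n!$ is absent [S2].

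We solve both problems.

**Theorem A.** For every $n\ge1$, $I_n(q)\ne0$ for $|q|\le1$. Equivalently, every complex zero $p\neq0$ of $\mathbb P(G(n,p)\text{ is connected})$ satisfies $|1-p|<1$.

**Theorem B.** For $|q|\le1$, $q\ne1$, the function $F(\cdot,q)$ has a unique zero $x_0(q)$ of least modulus. This zero is simple, and it is analytic in $|q|<1$. For $0<|q|<1$, every other zero $x$ satisfies $|x_0(q)|<|q|\,|x|$. Consequently
$$C_n(q)=-(n-1)!\,x_0(q)^{-n}\big(1+O_q(|q|^n)\big).$$

**Theorem C.** Write $\log(-x_0(q))=\sum_{n\ge1}\ell_nq^n$. Then $0<n\ell_n<2$ for all $n$, and $n\ell_n\to1$. Hence all Taylor coefficients of $(-x_0(q))^s$ are positive for every $s>0$.

We do not prove Sokal's conjectures on the higher zeros, or his stronger sign conjecture for $1/x_0$.

**Method.** We work on the circle $q=e^{-i\theta}$. The difficulty is that the zeros of $F$ crowd together as $\theta\to0$. We show that raising all zeros to the $m$-th power (Graeffe's transformation) gives a series of the same form as $F$, with $\binom n2$ replaced by a random variable of small variance. This reduces all scales to one compact range of parameters, which is handled by an eight-row numerical table. Positivity comes from a separate argument, which shows that $x_0$ rotates monotonically as $q$ moves around the circle.

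**Notation.** Put $f(x)=F(-x,q)$, so that $f'(x)=-f(qx)$. Let $\xi_1,\xi_2,\dots$ be its zeros, with multiplicity, in order of increasing modulus. Then
$$\log f(x)=-\sum_{n\ge1}p_n\frac{x^n}n,\qquad p_n=\frac{(1-q)^{n-1}I_n(q)}{(n-1)!}.$$
Since $|f(x)|\le e^{|x|}$ for $|q|\le 1$, Hadamard factorization gives $p_n=\sum_j\xi_j^{-n}$ for $n\ge2$.

## 2. Raising the zeros to a power

Write $q=e^{-\tau}$ and $\kappa_m=\tau^{m-1}m^{m-1}/m!$.

**Lemma 1.** There are bounded real random variables $A_{m,j}$, not depending on $\tau$, with $A_{m,0}=0$ and $A_{1,j}=\binom j2$, such that
$$\prod_{\omega^m=1}f(\omega x)=\sum_{j\ge0}\frac{(-\kappa_mx^m)^j}{j!}\,\mathbb E\,e^{-\tau A_{m,j}}.$$

*Proof.* The left side is $\exp(-\sum_l p_{lm}x^{lm}/l)$. Its coefficient of $(-x^m)^j$ is
$$\frac1{j!}\sum_{\pi\in S_j}\operatorname{sgn}(\pi)\prod_{\text{cycles }c\text{ of }\pi}p_{m|c|}.\tag{1}$$
This is entire in $\tau$, so we may assume $\tau>0$.

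On $[0,\infty)$ consider the kernel $k(s,t)=\tau e^{-\tau s}\mathbf 1_{t\le s+1}$, and let $t_n=\int\prod_{i\in\mathbb Z/n}k(s_i,s_{i+1})\,ds$. Let $e_{m,j}$ be the expression (1) with $t$ in place of $p$. We evaluate it by the Karlin–McGregor method. The Cauchy–Binet formula gives
$$e_{m,j}=\int\prod_{i\in\mathbb Z/m}\det\big[k(s_i^a,s_{i+1}^b)\big]_{a,b\le j}\,ds,$$
integrated over $0\le s_i^1<\dots<s_i^j$.

The rows of the matrix $[\mathbf 1\{s_{i+1}^b\le s_i^a+1\}]$ are initial segments of ones, of nondecreasing lengths. Its determinant is therefore $1$ if
$$s_{i+1}^a\le s_i^a+1\quad(a\le j),\qquad s_i^a+1<s_{i+1}^{a+1}\quad(a<j),$$
and $0$ otherwise. So $e_{m,j}=\tau^{mj}\int\exp(-\tau\sum s_i^a)\,ds$, taken over these constraints.

Write $s_i^a=h_a+y_i^a$ with $y_0^a=0$. The first family of constraints puts each shape $y^a$ in a simplex of volume $m^{m-1}/(m-1)!$. Given the shapes, all remaining constraints are lower bounds on $h_1,h_2-h_1,\dots,h_j-h_{j-1}$. Integrating over these variables gives $e^{-\tau A}/(j!(m\tau)^j)$, where $A$ is the infimum of $\sum s_i^a$ for the given shapes. Let $A_{m,j}$ be this infimum for independent uniform shapes. Then
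$$e_{m,j}=\kappa_m^j\,\mathbb Ee^{-\tau A_{m,j}}/j!.$$
For $m=1$ the infimum is $\binom j2$. Hence $\exp(-\sum t_nx^n/n)=f(x)$, so $t_n=p_n$. ∎

In particular $p_n=\kappa_n\mathbb Ee^{-\tau A_{n,1}}$. (Related volume formulas for $I_n$ appear in [ABRS].) Let $\mu_n$ and $\sigma_n^2$ be the mean and variance of $A_{n,1}$. We estimate them using two published results on Ramanujan's function $Q(n)=\sum_{k=1}^n \frac{n!}{(n-k)!\,n^k}$.

* Let $D$ be the number of inversions of a uniform tree on $n$ vertices, plus an independent uniform element of $\{0,\dots,n-1\}$. This is the total displacement in a full hash table [Kn]. By [FPV],
$$\mathbb ED=\tfrac n2(Q(n)-1),\qquad\mathbb ED^2=\tfrac n{12}\big(5n^2+4n-1-8nQ(n)\big).$$
* By [FGKP], $Q(n)=\frac{n!e^n}{2n^n}-\frac13-\frac4{135(n+k_n)}$ with $\frac2{21}\le k_n\le\frac8{45}$.

Write $n!=\sqrt{2\pi n}(n/e)^ne^{r_n}$. Robbins' bounds $\frac1{12n+1}<r_n<\frac1{12n}$ then give
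$$Q(n)=\sqrt{\pi n/2}-\tfrac13+\eta_n,\qquad 0.066\le\sqrt n\,\eta_n\le0.109.\tag{2}$$

We have $p_n/\kappa_n=\big(\frac{1-e^{-\tau}}\tau\big)^{n-1}I_n(q)/n^{n-2}$. So $A_{n,1}$ is distributed as the number of inversions plus $n-1$ independent uniform variables on $[0,1]$. It follows that
$$\mu_n=\tfrac n2(Q(n)-1),\qquad \sigma_n^2=\tfrac{n^2}{12}\Big(5n+\tfrac13-3\big(Q(n)+\tfrac13\big)^2\Big).$$
By (2),
$$\mu_n\le\sqrt{\pi/8}\,n^{3/2},\qquad\sigma_n^2\le\big(\tfrac5{12}-\tfrac\pi8\big)n^3<0.024\,n^3.\tag{3}$$

Define
$$b_m=\frac{\kappa_{2m}}{\tau\kappa_m^2}=\frac{m4^m}{2\binom{2m}m},\qquad V_j=0.031\,j+0.172\binom j2+0.159\binom j3.$$
Let $c_m=1-1/m$ for $m\le4$, and $c_m=1$ for $m\ge5$.

**Lemma 2.** We have $A_{m,j}=j\mu_m+b_m\big(\binom j2+X_j\big)$, where $\mathbb EX_j=0$ and $\mathbb EX_j^2\le c_mV_j$.

*Proof.* Put $b=b_m$, $b'=\kappa_{3m}/(\tau^2\kappa_m^3)$ and $\Delta=\mu_{2m}-2\mu_m$. Since $p_{lm}/p_m^l=O(\tau^{l-1})$, formula (1) gives
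$$\frac{\mathbb Ee^{-\tau A_{m,j}}}{(\mathbb Ee^{-\tau A_{m,1}})^j}=1-\binom j2b\tau(1-\Delta\tau)+2\binom j3b'\tau^2+3\binom j4b^2\tau^2+O(\tau^3).$$
Taking logarithms gives the stated mean, and
$$\mathbb EX_j^2=\frac{\sigma_m^2}{b^2}\,j+\Big(\frac{2\Delta}b-1\Big)\binom j2+\Big(\frac{4b'}{b^2}-6\Big)\binom j3.\tag{4}$$
Robbins' bounds give
$$b=\tfrac{\sqrt\pi}2m^{3/2}e^{2r_m-r_{2m}}\ge\tfrac{\sqrt\pi}2m^{3/2}\big(1+\tfrac1{9m}\big)\tag{5}$$
and $b'/b^2=8\cdot3^{-3/2}e^{2r_{2m}-r_m-r_{3m}}\le8\cdot3^{-3/2}$. By (2),
$$\Delta\le(\sqrt2-1)\sqrt{\pi/2}\,m^{3/2}+0.012\,m^{1/2}\le(2-\sqrt2)b.$$
So the three coefficients in (4) are at most $\frac5{3\pi}-\frac12$, $3-2\sqrt2$ and $32\cdot3^{-3/2}-6$. These are less than $0.031$, $0.172$ and $0.159$.

For $m=1$ the coefficients vanish. For $m=2,3,4$, the exact formulas bound them by
$$(0.012,\,0.079,\,0.076),\qquad(0.017,\,0.108,\,0.103),\qquad(0.020,\,0.123,\,0.117),$$
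respectively. This gives the factor $c_m$. ∎

Now take $\tau=i\theta$ and put $\Theta=b_m\theta$. The two lemmas say that
$$g_\Theta(x)=\sum_{j\ge0}\frac{(-x)^j}{j!}\,\mathbb E\,e^{-i\Theta\left(\binom j2+X_j\right)}\quad\text{has the zeros}\quad\kappa_me^{-i\theta\mu_m}\xi_j^m.\tag{6}$$

The next lemma shows that one small zero of such a series forces a gap.

**Lemma 3.** Let $g(x)=\sum d_jx^j/j!$ with $d_0=1$ and $|d_j|\le1$. Let $x_1,x_2,\dots$ be its zeros in order of modulus. If $|x_1|\le L\le1.09$, then $|x_2|>1.09$, and for real $l\ge2$,
$$\sum_{j\ge2}|x_1/x_j|^l\le\Phi(L,l):=(0.827L^2)^l+(L/\sqrt6)^l+4(L/\sqrt{12})^l.$$

*Proof.* Jensen's formula and Parseval's identity give
$$r^k/|x_1\cdots x_k|\le J(r):=\Big(\sum_j r^{2j}/j!^2\Big)^{1/2}.$$
We have $J(2.3)<4.37$, so $|x_1x_2|^{-1}<0.827$. This proves the first claim.

By Cauchy–Schwarz, $J'\le J$. Taking $r=k\ge3$ therefore gives $|x_1\cdots x_k|^{-1}\le4.37e^{-2.3}(e/k)^k$. This expression is below $0.827$ at $k=2$, and its consecutive ratios are at most $(k(k-1))^{-1/2}$. Hence
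$$\prod_{j=2}^k|x_1/x_j|\le0.827L^2\prod_{j=3}^k\frac L{\sqrt{j(j-1)}}\qquad(k\ge2).$$
By Weyl's majorization inequality, domination of the partial products of a decreasing sequence implies domination of the sums of $l$-th powers. Finally, $\sum_{j\ge4}(j(j-1))^{-l/2}\le12^{1-l/2}/3$. ∎

## 3. The leading zero on the unit circle

Let $q=e^{-i\theta}$ with $0<\theta\le\pi$. The other half of the circle follows by conjugation.

If $\theta\ge3/4$, put $m=1$. Otherwise let $m\ge2$ be the least integer with $\Theta=b_m\theta\ge0.9$. Since $b_2=8/3$ and $b_m/b_{m-1}=2m^2/((m-1)(2m-1))$, we have
$$\Theta<2\ \ (m=2),\qquad\Theta<1.62\ \ (m=3),\qquad\Theta<1.4\ \ (m=4),\qquad\Theta<1.25\ \ (m\ge5).\tag{7}$$

**Proposition 4.** The function $f$ has a unique zero $\xi=Re^{i\alpha}$ of least modulus, and it is simple. Moreover:

1. If $n\ge3$ and $\theta^2n^3\ge82$, then $n\ge3m$ and $\sum_{j\ge2}|\xi/\xi_j|^n\le0.99$.
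2. $R<1$ for $\theta\ge\pi/2$; $R\le1.09$ for $\theta\ge3/4$; and $R\le0.91/\theta$ for $\theta<3/4$.
3. If $\theta\le2$, then $m(\alpha+\pi/2)-\theta\mu_m\in[0.8,1.7]+2\pi\mathbb Z$.

*Proof.* **Step 1: a small zero for $\theta\ge\pi/2$.** Let $|z|=1$, $P=z^2-z$ and $t=|P|$. Then $\operatorname{Re}P=-t^2(3-t^2)/2$. If $t\ge0.72$, then $|P+q/2|\ge0.22$. Otherwise $\operatorname{Re}P\le0$ and $\operatorname{Re}q\le0$, so
$$|P+q/2|^2\ge t^2+\tfrac14-|\operatorname{Im}P|\ge(t-\tfrac12)^2+\tfrac18t^3(3-t^2)^2\ge(t-\tfrac12)^2+\tfrac34t^3>0.05.$$
Taking $x=1/z$, we get $|1-x+qx^2/2|>e-5/2$ on $|x|=1$. This quadratic has the zero $2/(1+\sqrt{1-2q})$ in the open unit disc. By Rouché's theorem, $f$ also has a zero there.

**Step 2: a small zero of $g_\Theta$ at the tabulated values of $\Theta$.** Given $\Theta$, a point $e^u=R_0e^{i\varphi}$, a radius $\delta$ and a number $c\ge c_m$, define
$$a_j=\frac{(-e^u)^je^{-i\Theta\binom j2}}{j!},\qquad H_k=\sum_j(j-1)^ka_j,\qquad\psi=\arg H_1\in(0,2\pi),$$
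$$U=\sum_j|a_j|\sum_{k\ge3}\frac{(|j-1|\delta)^k}{k!},\qquad E(t)=\frac{c\,\Theta^2}2\sum_jV_j|a_j|e^{(j-1)t},\qquad E_\pm=E(\pm\delta).$$
In closed form, with $y=R_0e^t$,
$$E(t)=\tfrac12c\,\Theta^2e^{y-t}(0.031y+0.086y^2+0.0265y^3).$$

For $|\zeta|=1$, put
$$G=e^{-i\psi}\,\bar\zeta\,e^{-\delta\zeta}g_\Theta(e^{u+\delta\zeta}).$$
If $\operatorname{Re}G>0$ for all such $\zeta$, the argument principle gives a zero $e^{u+w}$ of $g_\Theta$ with $|w|<\delta$.

By Lemma 2, $|\mathbb Ee^{-i\Theta X_j}-1|\le c\,\Theta^2V_j/2$. Replacing every $X_j$ by $0$ therefore changes $G$ by at most $E(\delta\operatorname{Re}\zeta)$. By convexity, this is at most
$$\tfrac12(E_++E_-)+\tfrac12(E_+-E_-)\operatorname{Re}\zeta.$$
Expanding $e^{(j-1)\delta\zeta}$ to second order now gives
$$\operatorname{Re}G\ge M:=\delta|H_1|-|H_0|-U-\tfrac12(E_++E_-)-\tfrac12\big|\delta^2e^{-i\psi}H_2-E_++E_-\big|.$$

In the table, the first five columns are exact inputs. The next five are rounded, and the last is a lower bound. In every row $|H_0|<0.0011$. The terms with $j\ge12$ contribute less than $10^{-4}$ to each series.

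| $\Theta$ | $c$ | $R_0$ | $-\varphi$ | $\delta$ | $-H_1$ | $H_2$ | $U$ | $E_+$ | $E_-$ | $M\ge$ |
|---|---|---|---|---|---|---|---|---|---|---|
| 0.75 | 0 | 1.035 | 0.704 | 0.050 | $1.105+0.956i$ | $1.13-1.67i$ | 0.000 | 0 | 0 | 0.068 |
| 0.90 | 0 | 0.947 | 0.623 | 0.136 | $1.230+0.764i$ | $0.73-1.26i$ | 0.002 | 0 | 0 | 0.179 |
| 0.90 | 1 | 0.947 | 0.623 | 0.136 | $1.230+0.764i$ | $0.73-1.26i$ | 0.002 | 0.176 | 0.105 | 0.015 |
| 1.05 | 1 | 0.887 | 0.549 | 0.192 | $1.292+0.612i$ | $0.56-0.93i$ | 0.004 | 0.221 | 0.110 | 0.042 |
| 1.25 | 1 | 0.832 | 0.463 | 0.242 | $1.330+0.455i$ | $0.49-0.61i$ | 0.008 | 0.285 | 0.123 | 0.035 |
| 1.40 | 3/4 | 0.804 | 0.405 | 0.271 | $1.338+0.364i$ | $0.49-0.44i$ | 0.010 | 0.256 | 0.102 | 0.091 |
| 1.62 | 2/3 | 0.776 | 0.328 | 0.307 | $1.339+0.260i$ | $0.51-0.27i$ | 0.014 | 0.295 | 0.107 | 0.085 |
| 2.00 | 1/2 | 0.751 | 0.216 | 0.339 | $1.302+0.139i$ | $0.66-0.09i$ | 0.018 | 0.326 | 0.108 | 0.060 |

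**Step 3: interpolation.** Let $\theta\le2$. By (7), $\Theta$ lies between two consecutive rows that both have $c\ge c_m$. Keep $m$ and $\zeta$ fixed, and interpolate $u,\delta,\psi$ linearly in $\Theta$ on this interval.

Each term of $G$ is then the expectation of the exponential of an affine function of $\Theta$. Since $\mathbb EX_j=0$, we get $|d^2G/d\Theta^2|\le K$, where
$$K=\sum_jW_j\Big[\Big(\big|ju'-i\tbinom j2-i\psi'\big|+|j-1|\,|\delta'|\Big)^2+V_j\Big].$$
Here $W_j$ is the larger of the two endpoint values of $R_0^je^{|j-1|\delta}/j!$.

Let the interval have length $h$ and endpoint margins $M_0,M_1$. At relative position $t\in[0,1]$,
$$\operatorname{Re}G\ge(1-t)M_0+tM_1-\tfrac12Kh^2t(1-t).$$
This is positive when $(\sqrt{M_0}+\sqrt{M_1})^2>Kh^2/2$, which holds on all six intervals:

| interval | 0.75–0.9 | 0.9–1.05 | 1.05–1.25 | 1.25–1.4 | 1.4–1.62 | 1.62–2 |
|---|---|---|---|---|---|---|
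| $K\le$ | 15 | 8.5 | 5.8 | 4.5 | 4 | 3.4 |
| $Kh^2/2\le$ | 0.169 | 0.096 | 0.116 | 0.051 | 0.097 | 0.246 |
| $(\sqrt{M_0}+\sqrt{M_1})^2\ge$ | 0.46 | 0.107 | 0.153 | 0.23 | 0.35 | 0.287 |

Thus $g_\Theta$ has a zero $e^{u+w}$ with $|w|<\delta$.

**Step 4: conclusions.** The zero just found has modulus at most $L=R_0e^\delta\le1.09$. For $\theta>2$, Step 1 gives the same with $L=1$. By Lemma 3 and (6), this zero equals $\kappa_me^{-i\theta\mu_m}\xi_1^m$, and $|\xi_1|<|\xi_2|$. Comparing arguments proves part 3, because $\pi/2+\varphi\pm\delta\in[0.8,1.7]$ in every row.

Part 2 is now clear for $m=1$. For $m\ge2$, comparing moduli gives $(\theta R)^m\le1.09\,\theta\,m!/m^{m-1}\le0.91^m$.

For part 1, put $l=n/m$. By (5), $l\ge4\Theta^{-2/3}$, so $l\ge3$ when $m\ge4$. If $m=2$, then $\theta<0.75$ forces $n\ge6$. If $m=3$, then $\theta<0.3375$ forces $n\ge9$. So $l\ge3$ in every case.

Split the range of $\Theta$ at $0.9$, $1.05$, $1.25$ and $1.4$. On the five pieces we may use Lemma 3 with $(L,l)$ replaced by
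$$(1.09,\,4.29),\quad(1.085,\,3.87),\quad(1.075,\,3.44),\quad(1.06,\,3.19),\quad(1.055,\,3).$$
At each of these pairs $\Phi<0.99$. ∎

## 4. The leading zero rotates monotonically

By Proposition 4, $\xi$ depends smoothly on $\theta\in(0,\pi]$. At $\theta=\pi$ we have $f(x)=\cos x-\sin x$ and $\xi=\pi/4$. Choose $\alpha(\theta)$ continuously, with $\alpha(\pi)=0$.

**Proposition 5.** For $0<\theta<\pi$ we have $\alpha'(\theta)>0$ and $-\pi/2<\alpha(\theta)<0$.

Put $T(x)=xf(qx)/f(x)=-xf'(x)/f(x)$ and $N(x)=r\,\partial_r|f(x)|^2$, where $r=|x|$. Since $\partial_qf(x)=\frac12x^2f(q^2x)$, implicit differentiation gives
$$\frac{d\log\xi}{d\theta}=-\frac i2T(q\xi),\qquad\alpha'=-\frac12\operatorname{Re}T(q\xi)=\frac{N(q\xi)}{4|f(q\xi)|^2}.\tag{8}$$

Write $x=-ire^{i\gamma}$. Multiply the series for $f$ by its conjugate, use $\binom a2-\binom b2=\frac12(a-b)(a+b-1)$, and apply the binomial theorem to the terms with $a+b=n$. This gives
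$$|f(x)|^2=\sum_{n\ge0}\frac{(2rs_n)^n}{n!},\qquad N(x)=\sum_{n\ge1}\frac{(2rs_n)^n}{(n-1)!},\qquad s_n=\sin\Big(\frac{(n-1)\theta}2-\gamma\Big).\tag{9}$$

### 4.1. Proof for $\pi/2\le\theta<\pi$

Put $\varepsilon=\pi-\theta$ and $a=\alpha+\varepsilon/2$. We have $\log2\le R<1$; the lower bound holds because $1\le e^R-1$ at a zero.

**Claim.** If $0\le a\le\varepsilon/2$, then $N(q\xi)>0$.

By (9),
$$N(q\xi)=\sum_{n\text{ odd}}(-1)^{\frac{n-1}2}\frac{(2R)^n\cos^n(a+n\varepsilon/2)}{(n-1)!}+\sum_{n\ge2\text{ even}}\frac{(2R)^n\sin^n(a+n\varepsilon/2)}{(n-1)!}.$$

*Suppose $\varepsilon\ge\pi/5$.* Let $y=\cos(a+\varepsilon/2)\ge0$. Since $\cos(a+3\varepsilon/2)\le\min(y,\cos\frac{3\pi}{10})$, the terms $n=1,3$ total at least $0.6yR^2$. The terms $n\ge4$ total at least $-1.53R^2$. The term $n=2$ is $4R^2\sin^2(a+\varepsilon)$, with $a+\varepsilon\in[\pi/5,3\pi/4]$. If $a+\varepsilon\ge\pi/4$, this term is at least $2R^2$. Otherwise it is at least $1.38R^2$, and $y\ge0.7$. In both cases the sum is positive.

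*Suppose $\varepsilon\le\pi/5$.* Add the identity $N(\xi)=0$ term by term. Its series is the one above, with $a$ replaced by $a-\varepsilon$ and the signs of the odd terms reversed. We bound the combined terms.

* The terms $n=1,2$ give
$$4R^2\big(\sin^2(a+\varepsilon)+\sin^2a\big)-4R\sin a\sin\tfrac\varepsilon2\ \ge\ 4R^2\sin^2\varepsilon-\sin^2\tfrac\varepsilon2\ \ge\ 3.4R^2\sin^2\varepsilon.$$
* The terms $n=3,5$ give
$$R^3\int_{a+\varepsilon/2}^{a+3\varepsilon/2}\Big(12\cos^2t\sin t-\tfrac{20}3R^2\cos^4(t+\varepsilon)\sin(t+\varepsilon)\Big)dt.$$
Here $|\cos(t+\varepsilon)|\le\cos t$ and $\sin(t+\varepsilon)\le\sin t+\sin\varepsilon$. So the integrand is at least $\big(\frac{16}3\min(t/\varepsilon,1)-\frac{20}3\big)\sin\varepsilon$. The total is at least $-2R^2\varepsilon\sin\varepsilon\ge-2.14R^2\sin^2\varepsilon$.
* The term $n=7$ and the even terms are nonnegative.
* For odd $n\ge9$, the two cosine powers differ by at most $n^2\varepsilon^2/2$. These terms total at least $-0.56R^2\varepsilon^2\ge-0.65R^2\sin^2\varepsilon$.

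Since $3.4>2.14+0.65$, the claim follows.

It remains to show that $0<a<\varepsilon/2$ throughout. At $\theta=\pi$ we have $T(q\xi)=0$. So, as $\varepsilon\to0$, we get $\xi=\pi/4+O(\varepsilon^2)$ and $f''(\xi)=qf(q^2\xi)=O(\varepsilon)$. Taylor expansion of $f(q^2\xi)$ at $\xi$ gives
$$T(q\xi)=(q-q^3)(\pi/4)^2+O(\varepsilon^3).$$
Hence $\alpha'=2(\pi/4)^2\varepsilon^2+O(\varepsilon^3)$, and $0<a<\varepsilon/2$ for small $\varepsilon$.

The value $a=0$ never occurs. Indeed $f(Re^{-i\varepsilon/2})=\sum_n\pm R^ne^{i\varepsilon n(n-2)/2}/n!$, so
$$|\operatorname{Im}f(Re^{-i\varepsilon/2})|\ge\sin\tfrac\varepsilon2\,\Big(R-\sum_{n\ge3}\frac{n(n-2)}{n!}R^n\Big)>0,$$
because $R<1$ and $\sum_{n\ge3}n(n-2)/n!=1$. By the claim and (8), $\alpha$ keeps decreasing as $\theta$ decreases, so it cannot return to $0$. This proves the proposition on $[\pi/2,\pi)$.

### 4.2. Proof for $0<\theta\le\pi/2$

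**An initial arc.** We first show that
$$N(-ire^{i\gamma})>0\qquad\text{for }0<r\le R,\ -\theta\le\gamma\le0.\tag{10}$$
In (9), the terms $n=1,3$ and all even terms are nonnegative. The term $n=2$ is at least $B=4r^2\sin^2(\theta/2)$.

If $\theta\ge3/4$, then $r\le1.09$. Since $s_1+s_5=2s_3\cos\theta\ge0$ and $\frac43r^5\le2r$, the terms $n=1,5$ have a nonnegative sum. The odd terms with $n\ge7$ total at most $0.08\cdot4r^2<B$ in absolute value.

If $\theta<3/4$, then $r\le0.91/\theta$. A negative term needs an odd $n$ with $(n+1)\theta>2\pi$. Let $k\ge9$ be the least such $n$. Using $\sin^2(\theta/2)\ge0.95\,\theta^2/4$ and Stirling's bound,
$$\frac{(2r)^k}{(k-1)!\,B}\le\frac{0.91^{k-2}}{0.95}\,\frac{((k+1)/\pi)^k}{(k-1)!}\le\frac{0.91^{k-2}}{0.95}\,e\sqrt{\frac k{2\pi}}\Big(\frac e\pi\Big)^k<\frac12.$$
Beyond $k$, the bounds $(2r)^n/(n-1)!$ for successive odd $n$ have ratio less than $0.1$. This proves (10).

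**Propagation along the circle.** Put $\gamma_*=\alpha+\pi/2$ and assume $0<\gamma_*\le\pi/2$. We show that $N>0$ on the whole arc $x=-iRe^{i\gamma}$, $-\theta\le\gamma<\gamma_*$. The argument is in the spirit of Sturm theory for delay equations [MS].

Let $\chi(\gamma)$ be a continuous argument of $f(x)$ on $[-2\theta,\gamma_*)$. Then
$$\beta(\gamma)=\gamma+\chi(\gamma-\theta)-\chi(\gamma)$$
is an argument of $iT(x)$, and
$$\chi'=\frac N{2|f|^2}=-|T|\sin\beta.\tag{11}$$
Since $iT\sim1/(\gamma_*-\gamma)$ as $\gamma\uparrow\gamma_*$, the function $\beta$ tends to a multiple of $2\pi$ there. Also $\beta(0)\in(-\pi,0)$. Indeed, on circles of radius $r\le R$ the corresponding quantity is continuous in $r$, tends to $0$ with $r$, and has negative sine by (10).

Suppose that $\beta$ first leaves $(-\pi,0)$ at some $\gamma_0\in(0,\gamma_*)$. Then $\chi$ increases on $[-\theta,\gamma_0]$, and $\beta'(\gamma_0)=1+\chi'(\gamma_0-\theta)>0$. So $\beta(\gamma_0)=0$, and $\beta$ enters $(0,2\pi)$. Let $\gamma_1\le\gamma_*$ be the first later point at which $\beta$ tends to $0$ or $2\pi$. We claim that
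$$-\pi\le\chi(t)-\chi(s)\le s+\theta\qquad\text{whenever }\gamma_0-\theta\le s\le t\le s+\theta,\ \ t<\gamma_1.\tag{12}$$
For $t\le\gamma_0$ this holds because $\chi$ increases and $\chi(\gamma_0)-\chi(\gamma_0-\theta)=\gamma_0$. In general, a violation produces an earlier one:

* Suppose $(s,t)$ violates the left inequality. Decreasing $t$ if necessary, we may assume $\chi'(t)<0$. Then $t>\gamma_0$, and $\beta(t)<\pi$ by (11). Hence $\chi(s)>\chi(t)+\pi>\chi(t-\theta)+t$. So $(t-\theta,s)$ violates the right inequality.
* Suppose $(s,t)$ violates the right inequality. In the same way we may assume $\chi'(t)>0$. Then $t>\gamma_0$ and $\beta(t)>\pi$. Hence $\chi(s)<\chi(t)-s-\theta<\chi(t-\theta)-\pi$. So $(t-\theta,s)$ violates the left inequality.

Two such steps lower the second coordinate by at least $\theta$. This cannot continue forever, so (12) holds.

Now consider $\gamma_1$. If $\beta\to2\pi$ there, then $\chi(t)-\chi(t-\theta)\to\gamma_1-2\pi<-\pi$, contradicting (12). If $\beta\to0$, then by (11) $\chi$ decreases strictly, just before $\gamma_1$, to the limit $\gamma_1+\chi(\gamma_1-\theta)$. This contradicts (12) with $s=\gamma_1-\theta$. So $\gamma_0$ does not exist, and $N>0$ on the arc.

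The point $q\xi$ lies on this arc, at $\gamma=\gamma_*-\theta$. By (8), $\alpha'>0$ whenever $0<\gamma_*\le\pi/2$. This condition holds at $\theta=\pi/2$ by §4.1. As $\theta$ decreases, $\gamma_*$ decreases. It cannot reach $0$, by (10) and $N(\xi)=0$. This completes the proof of Proposition 5. ∎

## 5. Proofs of the theorems

### Proof of Theorem A

Since $I_1=I_2=1$, let $n\ge3$. Put $\theta_n=\sqrt{82}\,n^{-3/2}<2$. For $0<\theta\le\theta_n$, (3) gives
$$\operatorname{Re}\big(e^{i\theta\mu_n}p_n/\kappa_n\big)\ge1-\theta^2\sigma_n^2/2\ge0.016.\tag{13}$$
For $\theta_n\le\theta\le\pi$, Proposition 4 gives
$$|p_n\xi^n-1|\le0.99.\tag{14}$$
So $I_n$ has no zeros on the unit circle. Let $Z$ be its number of zeros inside. By (14), $I_n(-1)>0$. Also $I_n(1)>0$, so $Z$ is even.

Follow a continuous argument of $p_n$ for $\theta\in(0,\pi]$, starting from $(n-1)\pi/2$. Since $\arg(1-q)=(\pi-\theta)/2$, the argument principle shows that it ends at $-\pi Z$. Now fix $\theta=\theta_n$. By (13), the argument there is within less than $\pi/2$ of $(n-1)\pi/2-\theta\mu_n$. By (14), it is within less than $\pi/2$ of $-n\alpha-\pi Z$. With $\gamma_*=\alpha+\pi/2$, this gives
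$$\pi Z<\theta\mu_n-n\gamma_*+3\pi/2.\tag{15}$$

By Proposition 5, $\gamma_*>0$. By (3) and (5), $\theta\mu_m\le\Theta/\sqrt2\le\sqrt2$. Part 3 of Proposition 4 therefore gives $m\gamma_*\ge0.8+\theta\mu_m$. Put $l=n/m\ge3$. Then $\eta_n\le\eta_m$ by (2), so
$$n\gamma_*-\theta\mu_n\ge0.8\,l-\tfrac12\theta n\big(Q(n)-Q(m)\big)\ge0.8\,l-\sqrt{82\pi/8}\,\big(1-l^{-1/2}\big).$$
The last expression increases for $l\ge3$ and exceeds $-0.1$ at $l=3$. So (15) gives $Z<2$, and hence $Z=0$. ∎

### Proof of Theorem B

The case $|q|=1$ is Proposition 4. By Theorem A, the functions $h_n=(I_n/(n-1)!)^{1/n}$, normalized by $h_n(0)=1$, are analytic and zero-free on the closed disc. They satisfy $|h_n|\le e$.

By Proposition 4, $\theta R\le\pi$. Together with (13) and (14), this gives $|h_n|^n\ge0.01\,\theta_n\pi^{-n}$ on the circle. The same bound holds inside by the minimum principle.

For small $q>0$, the function $f$ has a strictly dominant zero $\xi_1$ near $1$, and $h_n\to1/((1-q)\xi_1)$. By Vitali's theorem, $h_n$ converges in the open disc to an analytic function $h$ with
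$$1/\pi\le|h|\le e.\tag{16}$$
(The passage from $C_n$ to $x_0$ by normal families follows [S1].)

Put $\xi(q)=1/((1-q)h(q))$. By the identity theorem, $f(\xi(q))=0$ throughout the disc. Since $|p_n|^{1/n}\to1/|\xi|$, the series $\log f$ has radius of convergence $|\xi|$. So $\xi$ is a zero of least modulus.

The function $f(x)/(1-x/\xi(q))$ is jointly analytic in $x$ and $q$. Its zero-free radius in $x$ is $|\xi_2(q)|$. By Hartogs' theorem, $\log|\xi/\xi_2|$ is subharmonic, and it is at most $0$. As $q\to0$ we have $qf(x/q)\to-x+x^2/2$ locally uniformly, so $|q\xi_2|\to2$. Hence $\log|\xi/(q\xi_2)|$ extends subharmonically to $0$, with value $-\log2$. Its upper limit at the unit circle is at most $0$, so it is negative throughout the disc.

Thus $|\xi|<|q||\xi_2|$. All claims follow, with $x_0=-\xi$. ∎

### Proof of Theorem C

By uniqueness of the leading zero, $\xi(q)$ is continuous on the closed disc minus $\{1\}$. The function $\log\xi=\sum\ell_nq^n$ is real on $[-1,1)$. So its imaginary part at $e^{-i\theta}$ is the function $\alpha(\theta)$ of §4.

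By (16), $\log h$ has bounded real part. Therefore $\log\xi=-\log(1-q)-\log h$ lies in the Hardy space $H^2$, and $\alpha(\theta)=-\sum\ell_n\sin n\theta$ in $L^2$. Integrating by parts, with $\alpha$ bounded and $\alpha(\pi)=0$, gives
$$n\ell_n=\frac2\pi\int_0^\pi(1-\cos n\theta)\,\alpha'(\theta)\,d\theta.$$
By Proposition 5, $\alpha'>0$ and $\int_0^\pi\alpha'\le\pi/2$. Hence $0<n\ell_n<2$.

By the Riemann–Lebesgue lemma, $n\ell_n$ converges. The limit is $1$, because (16) gives $\log\xi(q)=-\log(1-q)+O(1)$ as $q\uparrow1$. Finally, $(-x_0)^s=\exp(s\sum\ell_nq^n)$ has positive coefficients for every $s>0$. ∎

## References

* [ABRS] G. Alsmeyer, A. Bostan, K. Raschel, T. Simon, *Persistence for a class of order-one autoregressive processes and Mallows–Riordan polynomials*, Adv. Appl. Math. 150 (2023).
* [B] P. Buys, *Density of reliability roots of simple graphs in the unit disk*, arXiv:2604.07541.
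* [BC] J. I. Brown, C. J. Colbourn, *Roots of the reliability polynomial*, SIAM J. Discrete Math. 5 (1992).
* [D] A. Dyachenko, *On certain class of entire functions and a conjecture by Alan Sokal*, arXiv:1309.7551.
* [FGKP] P. Flajolet, P. Grabner, P. Kirschenhofer, H. Prodinger, *On Ramanujan's Q-function*, J. Comput. Appl. Math. 58 (1995).
* [FPV] P. Flajolet, P. Poblete, A. Viola, *On the analysis of linear probing hashing*, Algorithmica 22 (1998).
* [Kn] D. E. Knuth, *Linear probing and graphs*, arXiv:cs/9801103.
* [Ku] A. Kuznetsov, *On series expansions of zeros of the deformed exponential function*, arXiv:2412.02462.
* [MN1] T. Monteil, K. Nurligareev, *Asymptotics for connected graphs and irreducible tournaments*, arXiv, 2022.
* [MN2] T. Monteil, K. Nurligareev, *Asymptotic probability of irreducibles III: Anti-SEQ*, arXiv:2605.25065.
* [MR] C. L. Mallows, J. Riordan, *The inversion enumerator for labeled trees*, Bull. Amer. Math. Soc. 74 (1968).
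* [MS] J. Mallet-Paret, G. R. Sell, *Systems of differential delay equations: Floquet multipliers and discrete Lyapunov functions*, J. Differential Equations 125 (1996).
* [RS] G. Royle, A. D. Sokal, *The Brown–Colbourn conjecture on zeros of reliability polynomials is false*, J. Combin. Theory Ser. B 91 (2004).
* [S1] A. D. Sokal, *Some wonderful conjectures (but almost no theorems) at the boundary between analysis, combinatorics and probability*, lectures at Queen Mary, London, 2011.
* [S2] A. D. Sokal, *The leading root of the partial theta function*, arXiv:1106.1003.
* [W] D. G. Wagner, *Zeros of reliability polynomials and f-vectors of matroids*, arXiv:math/9802047.
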